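\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\cmc}{\textsc{cmc}}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\res}{res}

\title[Components of the moduli space of cmc tori]
{Components of the moduli space of constant mean curvature tori in the 3-sphere}
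\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of constant mean curvature tori in the 3-sphere
has infinitely many compact connected components. They occur in every spectral
genus $g\ge3$, and infinitely many of them contain minimal tori. In contrast,
two non-embedded equivariant tori can be deformed into each other through
immersed equivariant constant mean curvature tori precisely when they are
regularly homotopic.
\end{abstract}

\maketitle

\section*{Introduction}

The round 3-sphere contains a large supply of immersed tori of constant mean
curvature (\cmc). Each of them is encoded by a hyperelliptic curve, its spectral
curve \cite{PinS,Hit,Bob}, and in every genus the curves of tori are dense among
the admissible ones \cite{CarS}. A generic torus moves in a one-parameter family
of spectral curves \cite{KSS}, and families of different spectral genus meet
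where a double point is opened. It is natural to ask which tori can be reached
from one another. Kilian, Schmidt and Schmitt answered this for equivariant tori:
their moduli space is connected once it has been completed by bouquets of spheres
\cite[Theorem~6.5]{KSS}. We determine what becomes of this theorem without the
completion, and then without equivariance.

A deformation through immersed \cmc\ tori preserves the regular homotopy class.
It also preserves embeddedness, by the classification of embedded tori due to
Brendle \cite{Bre} and Andrews and Li \cite{AndL}. We show that two non-embedded
equivariant \cmc\ immersions are joined by a path of equivariant \cmc\ immersions
as soon as they are regularly homotopic (Theorem~\ref{thm:equivariant}). It
follows that the uncompleted equivariant moduli space has exactly three
components.

One would like the same statement for all \cmc\ tori, or at least connectedness
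after a suitable completion. The analogue for cylinders is encouraging:
Hauswirth, Kilian and Schmidt \cite{HKS} deform the spectral data of every \cmc\
cylinder of finite type into data of genus zero. Our main result,
Theorem~\ref{thm:main}, shows that both statements fail for tori. Given $g\ge3$, a
real number $H$ and a regular homotopy class, the moduli space has infinitely
many \emph{compact} components, each containing a torus with these invariants and
no torus of spectral genus less than $g$. Adding degenerate limits cannot join
such a component to anything else. In particular there are minimal tori that
cannot be deformed through \cmc\ tori into an equivariant one.

The components arise where the deformation of \cite[Theorem~1.2]{KSS} is not
defined, namely at common roots of the two differentials. Along the unit circle
the logarithms of the two monodromy eigenvalues trace out a plane curve, and a
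common root on the circle is a cusp of this curve. We construct spectral curves
with two cusps. There the closing conditions have a nondegenerate critical point,
which for suitable sym points is an extremum. Nearby spectral data of tori
therefore form small circles. Such a circle need not be a component, since
branches of higher genus may bifurcate from it. To control them we keep the
periods of the first differential fixed and let only the second period of the
torus become long. Then bifurcation can occur only at a fixed finite set of
points, and we show that it never leads out of a small neighbourhood.

Period preserving deformations in the form used here go back to \cite{GriS,KSS},
and the construction of tori by opening double points and approximating periods by
rationals to \cite{EKT,Jag,CarS}. Common roots were studied for harmonic tori in
\cite{CarO} and in genus two in \cite{CKKS}. Closest to our local analysis are two
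recent papers, which do not impose the closing conditions in $\bbS^3$. Hasse,
Ogilvie and Schmidt \cite{HOS} prove that isoperiodic sets are smooth where there
is at most one simple common root. They compute the second derivative of the
Willmore energy at such a root, a one-cusp counterpart of
Lemma~\ref{lem:expansion}, and they find discrete invariants of the isoperiodic
sets of a fixed genus. Ogilvie \cite{Ogi} extends the smoothness to curves with
nodes on the unit circle. We need two common roots and arbitrary nodes, and prove
this case in Proposition~\ref{prop:manifold}.

\section{Spectral curve}

We fix notation and state what we use from \cite{PinS,Hit,Bob}, in the
normalization of \cite[Sections~1--3]{HKS}. Let $\bbT=\bbR^2/\bbZ^2$, and let
$\calX$ be the space of \cmc\ immersions $\bbT\to\bbS^3=\mathrm{SU}_2$ with the
$C^\infty$ topology. The moduli space $\calM$ is its quotient by the orientation
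preserving diffeomorphisms of $\bbT$ and isometries of $\bbS^3$.

For $f\in\calX$ there are a conformal coordinate $z$ on the universal cover, a
doubly periodic solution $\omega$ of $8\omega_{z\bar z}+\sinh2\omega=0$ and two
distinct \emph{sym points} $\lambda_k=e^{\mi\theta_k}\in\bbS^1$ such that, up to
isometry, $f=F_{\lambda_1}F_{\lambda_2}^{-1}$. Here
$dF_\lambda=F_\lambda\alpha_\lambda$, $F_\lambda(0)=1$ and
\[
 \alpha_\lambda=\frac14\begin{pmatrix}
 2\omega_z\,dz-2\omega_{\bar z}\,d\bar z&
 \mi\lambda^{-1}e^{\omega}dz+\mi e^{-\omega}d\bar z\\
 \mi e^{-\omega}dz+\mi\lambda e^{\omega}d\bar z&
 -2\omega_z\,dz+2\omega_{\bar z}\,d\bar z\end{pmatrix}.
\]
The mean curvature is $H=\cot\frac{\theta_2-\theta_1}{2}$. The coordinate $z$ is
unique up to translations and rotations, the latter accompanied by a rotation of
$\lambda$. Locally these data can be chosen to depend continuously on $f$.

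Let $M_1(\lambda),M_2(\lambda)$ be the monodromies of $F_\lambda$ along an
oriented basis $\tau_1,\tau_2$ of the period lattice, and let $\Delta_1,\Delta_2$
be their traces. The closing conditions are
$M_i(\lambda_1)=M_i(\lambda_2)=(-1)^{\epsilon_i}$. For the standard basis of
$\bbZ^2$ we obtain $\epsilon(f)\in\bbZ^2/2\bbZ^2$. This is the monodromy of the
spin lift of an adapted frame, so it classifies the four regular homotopy classes
of immersions $\bbT\to\bbS^3$, see \cite{Pin}.

We write $\lambda=e^{\mi\theta}$ with $\theta\in\bbC/2\pi\bbZ$, and a prime
denotes $d/d\theta$. Let $\calT_n$ be the $(n+1)$-dimensional real vector space of
functions $\lambda^{-n/2}p(\lambda)$ that are real for real $\theta$, where $p$ is
a polynomial of degree at most $n$. The \emph{top coefficient} is that of
$\lambda^{n/2}$. Suppose that $a\in\calT_{2g}$ is positive on $\bbR$ with $2g$
simple zeros, and that $b=(b_1,b_2)\in\calT_{g+1}^2$. We let
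\begin{equation}\label{eq:gamma}
 \gamma=(x,y)=\int\frac{b}{\sqrt a}\,d\theta
\end{equation}
be the primitive that is odd in $\lambda^{1/2}$ at $\lambda=0$. It is a
multivalued function on the curve $Y$ of genus $g$ given by
$\nu^2=\lambda^{g+1}a$. If the periods of $d\gamma$ are real, then $\gamma$ is
real for real $\theta$. We use the following facts.

\begin{itemize}
\item[(S1)] For $f\in\calX$ there is such a pair $(a,b)$ for which the joint
eigenvalues of $(M_1,M_2)$ are $(e^{\pi\mi x},e^{\pi\mi y})$. The periods of
$d\gamma$ lie in $2\bbZ^2$, and
$\gamma=\frac1{4\pi}(\tau_1,\tau_2)\lambda^{-1/2}+O(\lambda^{1/2})$. The zeros of
$a$ are the zeros of odd order of $\Delta_1^2-4$, and $\gamma\in\bbZ^2$ there. We
call $g$ the \emph{spectral genus} of $f$.
\item[(S2)] Conversely, let $d\gamma$ have periods in $2\bbZ^2$, let the
coefficients $\tau_1,\tau_2$ be an oriented real basis of $\bbC$, and let
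$\gamma\in\epsilon+2\bbZ^2$ at two distinct real points $\theta_1,\theta_2$. Then
these are the data of some $f\in\calX$ with $\epsilon(f)=\epsilon$.
\item[(S3)] Every $f\in\calX$ has a doubly periodic traceless solution
$\zeta=\sum_{k=-1}^n\zeta_k(z)\lambda^k$ of $d\zeta=[\zeta,\alpha_\lambda]$ that
vanishes for no $\lambda\in\bbC^\times$, with
$\lambda^{(1-n)/2}\zeta\in\mathfrak{su}_2$ for $|\lambda|=1$. The polynomial
$\lambda\det\zeta$ has degree $2n$, is independent of $z$, and has modulus $1/16$
at $\lambda=0$. The upper right entry of $\zeta_{-1}$ and the lower left entry of
$\zeta_0$ have moduli $e^{\omega}/4$ and $e^{-\omega}/4$.
\end{itemize}

\begin{lemma}\label{lem:apriori}
The common zeros of $\Delta_1^2-4$ and $\Delta_2^2-4$ lie in a compact subset of
$\bbC^\times$ that depends only on a bound for $\|\omega\|_{C^1}$.
\end{lemma}

\begin{proof}
At a common zero the commuting matrices $M_1,M_2$ have a common eigenvector with
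eigenvalues $\pm1$. It yields a nonzero row vector $\psi$ with
$d\psi=\psi\alpha_\lambda$ that is doubly periodic up to sign. A constant diagonal
conjugation turns $\alpha_\lambda$ into
$(\lambda^{-1/2}P_1+D_1)\,dz+(\lambda^{1/2}P_2+D_2)\,d\bar z$, where
$P_1^{-1},P_2,D_1,D_2$ are bounded in terms of $\|\omega\|_{C^1}$. Integration by
parts gives $\|\psi_z\|_{L^2}=\|\psi_{\bar z}\|_{L^2}$, and hence
$|\lambda|^{-1/2}\le C(1+|\lambda|^{1/2})$. The set of common zeros is invariant
under $\lambda\mapsto\bar\lambda^{-1}$, so the claim follows.
\end{proof}

\section{Components of the equivariant moduli space}

Let $\calE\subset\calX$ consist of the immersions that are equivariant under a
one-parameter group of isometries. We find its components by reducing the question
to one about pairs of lattice vectors. The numbering of results in \cite{KSS}
refers to the arXiv version.

\subsection{Flat tori}
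Regard $\bbS^3$ as the unit quaternions. Up to isometries and diffeomorphisms
isotopic to the identity, the flat \cmc\ tori are
\[
 f(t)=e^{\pi\mi\langle p,t\rangle}(\cos\psi+\mathrm{j}\sin\psi)\,
 e^{-\pi\mi\langle q,t\rangle},\qquad 0<\psi<\pi/2,
\]
where $p,q\in\bbZ^2$ are linearly independent and congruent modulo $2$. These
vectors are the values of $\gamma$ at the sym points, and $\epsilon(f)=p$ modulo
$2$. The map $f$ covers an embedded torus $\frac12|\det(p,q)|$ times. We write
$(p,q)\sim(\tilde p,\tilde q)$ if the corresponding tori are joined by a path in
$\calE$. This does not depend on $\psi$, and multiplication by $\mathrm{j}$ shows
that $(p,q)\sim(\pm p,\pm q)$ for all signs. We need two results of \cite{KSS}.

\begin{itemize}
\item[(E1)] Every element of $\calE$ is joined in $\calE$ to a flat torus
\cite[Propositions~2.7 and~2.8]{KSS}.
\item[(E2)] If $p_0=\alpha p+\beta q\in\bbZ^2$ and
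$0<\alpha-|\beta|<1<\alpha+|\beta|$, then $(p,q)\sim(p-2p_0,q)$ and
$(q,p)\sim(q,p-2p_0)$.
\end{itemize}
The path in (E2) is the non-rotational family of spectral genus one whose
integers satisfy
$\ell_0:\ell_1:\ell_2=1:(\alpha-|\beta|):(\alpha+|\beta|)$. The vector $p_0$ is the
value of $\gamma$ at the double point, and the change of the lattice vectors is
computed in the proof of \cite[Proposition~4.3]{KSS}.

\begin{lemma}\label{lem:embedded}
The embeddings form an open and closed subset of $\calX$. It lies in $\calE$ and
has connected image in $\calM$.
\end{lemma}

\begin{proof}
Openness is clear. Embedded \cmc\ tori are rotational \cite{AndL}. By
\cite[Theorem~5.6 and Lemma~5.9]{KSS} they consist of the family of embedded flat
tori and, for each $n\ge2$, families of $n$-lobed tori. These run from a flat
torus to a sphere bouquet and satisfy $|H|\ge\cot(\pi/n)$. So the image in $\calM$
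is connected. A convergent sequence in $\calX$ has bounded $H$ and bounded
curvature. It therefore meets only finitely many of these families and stays away
from the bouquets, so its limit is again on the list.
\end{proof}

\subsection{Connectedness}

\begin{lemma}\label{lem:lattice}
All pairs $(p,q)$ with $|\det(p,q)|>2$ and a given class modulo $2$ are
equivalent.
\end{lemma}

\begin{proof}
All vectors below lie in the given class. Suppose that the numbers
$|\det(p,q)|$, $|\det(r,q)|$ and $|\det(p,r)|$ satisfy the strict triangle
inequalities. After a change of sign we have $r=-sp+tq$ with $s>0$ and
$|1-s|<|t|<1+s$. Then $p_0=(p-r)/2$ satisfies the hypothesis of (E2). Hence
$(p,q)\sim(r,q)$ and $(q,p)\sim(q,r)$.

Fix $q$ and choose a basis of $\bbZ^2$ in which $q=(m,0)$ with $m\ge1$. Up to sign
the admissible vectors $p$ are $(m+2j,2n)$ with $j\in\bbZ$ and $n\ge1$. To
$p=(p',p'')$ we attach the interval with centre $p'/p''$ and radius $m/p''$, that
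is $[j/n,(j+m)/n]$. The triangle inequalities for $p,q,r$ say that the distance
between the two centres lies strictly between the difference and the sum of the
radii. In other words the intervals of $p$ and $r$ \emph{cross}: each has exactly
one endpoint in the interior of the other.

Let $m\ge2$, so that $q$ is not primitive. The intervals of $(j,n)$ and $(j+1,n)$
cross, and so do those of $(0,n)$ and $(-1,n+1)$. Thus all pairs $(p,q)$ with this
$q$ are equivalent, and likewise all pairs $(q,p)$.

Let $m=1$. Then $|\det(p,q)|>2$ means $n\ge2$. If $n$ is odd, one endpoint of
$[j/n,(j+1)/n]$ is not in $\frac1{n+1}\bbZ$, so this interval crosses one with
denominator $n+1$. We may therefore assume that $n$ is even. One endpoint is then
$l/n$ with $l$ odd. The vector $r=3(l,n)$ lies in our class, and its interval has
centre $l/n$ and radius $1/(3n)$. So $(p,q)\sim(r,q)$ with $r$ not primitive.

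In both cases we can go on to triple the other vector. So every pair is equivalent
to one in which neither vector is primitive. Given two such pairs $(p,q)$ and
$(\tilde p,\tilde q)$, choose a non-primitive $r$ parallel to neither $q$ nor
$\tilde q$. Then $(p,q)\sim(r,q)\sim(r,\tilde q)\sim(\tilde p,\tilde q)$.
\end{proof}

\begin{theorem}\label{thm:equivariant}
Two non-embedded equivariant \cmc\ immersions $\bbT\to\bbS^3$ are joined by a path
of equivariant \cmc\ immersions if and only if they are regularly homotopic. The
image of $\calE$ in $\calM$ has exactly three connected components: the embedded
tori, the non-embedded tori with $\epsilon=0$, and the non-embedded tori with
$\epsilon\ne0$.
\end{theorem}

\begin{proof}
A path in $\calE$ is a regular homotopy. Conversely, by (E1) and
Lemma~\ref{lem:embedded} a non-embedded $f\in\calE$ is joined to a flat torus with
$|\det(p,q)|>2$ and $p\equiv\epsilon(f)$, and Lemma~\ref{lem:lattice} applies. The
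three sets are nonempty, open and closed. They are connected because
$\mathrm{SL}_2(\bbZ)$ permutes the nonzero classes modulo $2$ transitively.
\end{proof}

\section{Spectral curves with two cusps}

We now construct the spectral curves near which the compact components will lie.
Put $W=\det(\gamma',\gamma'')=\det(b,b')/a$.

\begin{definition}
A pair $(a,b)$ as in \eqref{eq:gamma} is \emph{bicuspidal} if the following
conditions hold. The periods of $d\gamma$ are real, and the top coefficients of
$b_1,b_2$ are independent over $\bbR$. The vector $b$ vanishes at exactly two
points $\beta_1,\beta_2$, the \emph{cusps}. Both cusps are real, and
\[
 \kappa_k=\det(\gamma'',\gamma''')(\beta_k)\ne0\qquad(k=1,2).
\]
\end{definition}

Near a cusp $W=\frac12\kappa_k(\theta-\beta_k)^2+O((\theta-\beta_k)^3)$. We set
\[
 \chi(\theta)=\sin\tfrac{\theta-\beta_1}{2}\,\sin\tfrac{\theta-\beta_2}{2}\in\calT_2.
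\]

\begin{lemma}\label{lem:handle}
Let both zeros of $q=(\theta-\hat w)^2+I$ lie in an open disc. Suppose that
$\sqrt q\,\gamma'$ is holomorphic on the closed disc, and that the period of
$d\gamma$ along the boundary vanishes. Then, with $\sqrt q\sim\theta-\hat w$,
\begin{equation}\label{eq:handle}
 \gamma=(\xi,\eta)+\sqrt q\;v,\qquad
 (\xi,\eta)=\frac1{2\pi\mi}\oint\frac{\gamma\,d\theta}{\sqrt q},
\end{equation}
where $v=(v_1,v_2)$ is holomorphic on the disc. If the data depend analytically on
parameters, then so do $\xi,\eta$ and $v$.
\end{lemma}

\begin{proof}
For $I=0$ the function $\gamma$ is holomorphic. For $I\ne0$ it is single valued on
the double cover of the disc, and its differential is odd. This gives the first
formula, and the second follows from it. They determine $v$ on the boundary, and
Cauchy's formula gives the last claim.
\end{proof}

\begin{proposition}\label{prop:cusps}
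Let $g\ge3$ and $0<\phi<2\pi$. There is a bicuspidal pair of genus $g$ such that
$\beta_2-\beta_1\not\equiv\pi$ and $\det(b(\theta),b(\theta+\phi))$ does not vanish
identically.
\end{proposition}

\begin{proof}
We open $g-1$ double points on a curve of genus one, two of them at inflection
points of $\gamma$. Put $c=\cos\theta$ and
\[
 a^0=5-4c,\qquad b^0=(1-c_0c,\ \sin\theta).
\]
We choose $c_0$ so that the period around the zeros $\pm\mi\log2$ of $a^0$
vanishes; for the second component this is automatic. Then $1/c_0$ is a weighted
mean of $\cosh$ over $[-\log2,\log2]$, so $4/5<c_0<1$. Along the real line $x'>0$,
and $y$ as a function of $x$ satisfies
\[
 y_x=\frac{\sin\theta}{1-c_0c},\qquad
 y_{xx}=\frac{(c-c_0)\sqrt{a^0}}{(1-c_0c)^3},\qquad
 c_x=-\frac{\sin\theta\,\sqrt{a^0}}{1-c_0c}.
\]
Thus $y_{xx}$ has the two simple zeros $\pm\arccos c_0$. Logarithmic
differentiation shows that at these points
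\begin{equation}\label{eq:fourth}
 \frac{y_{xxxx}}{y_{xxx}}=6c_x\Bigl(\frac{c_0}{1-c_0^2}-\frac1{a^0}\Bigr)\ne0,
\end{equation}
since $a^0\ge1$ and $c_0>4/5$.

Take $w_1,w_2$ near $\pm\arccos c_0$, and fix distinct real points
$w_3,\dots,w_{g-1}$ away from these. For small real $t$ let
\[
 a=a^0\prod_{j}\bigl(1+t-\cos(\theta-w_j)\bigr),\qquad
 e=\prod_j\sqrt2\,\sin\tfrac{\theta-w_j}2 .
\]
We determine $b\in\calT_{g+1}^2$ by requiring that it has the top coefficients of
$eb^0$, and that the periods around the $g$ pairs of zeros of $a$ vanish. For each
component these are $g$ real linear equations in $g$ unknowns. At $t=0$ a solution
of the homogeneous system lies in $\calT_{g-1}$ and vanishes at every $w_j$. It is
a multiple of $e$, and hence zero because $d\theta/\sqrt{a^0}$ has nonzero period.
So $b$ is analytic in $(w,t)$ and equals $eb^0$ at $t=0$. For $t>0$ the $g$ cycles
span the part of $H_1(Y,\bbR)$ on which conjugation acts as $-1$. Therefore all
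periods of $d\gamma$ are real.

The vector $b^0$ has no zeros and nonzero top coefficients, so $b$ can vanish only
near the $w_j$. There Lemma~\ref{lem:handle} applies with $v_1\ne0$. The function
$(x-\xi)^2=qv_1^2$ has a nondegenerate minimum. Hence there is a real local
coordinate $u$, analytic in $(w,t)$, with
\[
 (x-\xi)^2=u^2+J,\qquad y-\eta=(x-\xi)\,U(u),
\]
where $U=v_2/v_1$. We have $J>0$ for $t>0$, while $J=0$ and $u=x-\xi$ for $t=0$.
Up to a nonvanishing factor,
\[
 b=\bigl(u,\ uU+(u^2+J)U_u\bigr).
\]
So for $t>0$ the only possible zero of $b$ near $w_j$ is $u=0$, and it is a zero
exactly when $U_u(0)=0$. At $t=0$ we have $U_u(0)=\frac12y_{xx}(w_j)$ and
$U_{uuu}(0)=\frac14y_{xxxx}(w_j)$. For $j\ge3$ there is thus no zero. For $j=1,2$
the implicit function theorem yields $w_1(t),w_2(t)$ with $U_u(0)=0$ at both
points. For small $t>0$ the differential $dx$ has a simple zero at $u=0$, and by
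\eqref{eq:fourth}
\[
 \frac{d}{du}\,\frac{dy}{dx}\Big|_{u=0}=\frac J2\,U_{uuu}(0)\ne0 .
\]
Since $W=x'^2(dy/dx)'$, this means $\kappa_1,\kappa_2\ne0$.

Finally, the cusps are close to $\pm\arccos c_0$. Away from the $w_j$ the quotient
$b_2/b_1$ is close to $\sin\theta/(1-c_0c)$, which does not have period $\phi$.
\end{proof}

\section{Deformations near two cusps}

In this section we describe the spectral data near a bicuspidal pair, allowing
finitely many double points to open. We then choose the sym points so that the
closing conditions have an extremum.

\subsection{The local manifold}
Let $(a,b)$ be bicuspidal. Let $w_1,\dots,w_r$, $r\ge0$, be distinct points at
which $ab_1\ne0$, forming a set invariant under conjugation. Choose $e\in\calT_r$
with these zeros, and put $G=g+r$ and $m_0=(ae^2,be)$.

For $m=(A,B)\in\calT_{2G}\times\calT_{G+1}^2$ near $m_0$ define $\gamma$ by
\eqref{eq:gamma} with $A,B$ in place of $a,b$. Outside small discs around the
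zeros of $ae$ the double cover does not depend on $m$, and we fix the branches of
$\gamma$ by fixed paths from $\lambda=0$. Near $w_j$ the function $A$ is a
nonvanishing multiple of $q_j=(\theta-\hat w_j)^2+I_j$. Let $(\xi_j,\eta_j)$ be
the integral in \eqref{eq:handle}, taken from a fixed base point on the circle
around $w_j$. It is analytic in $m$.

Let $\calN$ be the set of $m$ near $m_0$ at which the following have the same
values as at $m_0$:
\begin{itemize}
\item the periods of $d\gamma$ along $2g$ basic cycles of $Y$ and around the $w_j$;
\item the numbers $\xi_1,\dots,\xi_r$;
\item the top coefficient of $A$.
\end{itemize}
The last condition only removes the scaling of $(A,B)$ and the rotation of
$\lambda$.

We also need functions that measure the unfolding of the cusps. Choose a linear
form $\ell$ on $\bbR^2$ that is nonzero on $n_k=\gamma''_{m_0}(\beta_k)$. Let
$\hat\beta_k(m)$ be the zero of $\ell(\gamma')$ near $\beta_k$, and put
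$s_k(m)=2\kappa_k^{-1}\det(n_k,\gamma'(\hat\beta_k))$. Then $s_k=0$ exactly when
$\gamma'$ vanishes near $\beta_k$. A dot denotes a variation at fixed $\theta$.

\begin{proposition}\label{prop:manifold}
The equations defining $\calN$ have independent differentials at $m_0$, and
$\calN$ is an analytic manifold of dimension $r+3$. For a tangent vector at $m_0$
the function $Q=\det(\gamma',\dot\gamma)$ is a multiple of $\chi$, and
\begin{equation}\label{eq:etadot}
 x'(w_j)\,\dot\eta_j=Q(w_j)+\tfrac14W(w_j)\,\dot I_j .
\end{equation}
The vectors with $Q=0$ form a hyperplane. On it $\dot\gamma=\rho\gamma'$, where
$\rho$ is rational in $\lambda$ with at most simple poles at the $\beta_k$ and
$w_j$, and no other poles. The residues
\[
 \res_{\beta_k}\rho\,d\theta=\dot s_k,\qquad \res_{w_j}\rho\,d\theta=\tfrac12\dot I_j
\]
are linear coordinates on this hyperplane.
\end{proposition}

Here $I=(I_1,\dots,I_r)$ takes values in a real form of $\bbC^r$, because
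conjugate points $w_j$ have conjugate values $I_j$.

\begin{proof}
The equations are holomorphic in the coefficients of $(A,B)$, and their solution
set is invariant under conjugation. So we may count complex dimensions. There are
$4G+5$ unknowns and $2(2g+r)+r+2$ equations, the last two fixing the extreme
coefficients of $A$. It suffices to show that the linearized equations have at most
$r+3$ independent solutions.

Let $(\dot A,\dot B)$ be a solution. Then
\[
 \dot\gamma'=\frac{\dot B}{\sqrt A}-\frac{\dot A}{2A}\,\gamma' ,
\]
and $d\dot\gamma$ has neither periods nor residues. Hence $\dot\gamma$ is an odd
meromorphic function on $Y$ with at most simple poles over $\lambda=0,\infty$ and
over the zeros of $ae$. At a zero of $ae$ its polar part is parallel to $b$. So
the even function $Q$ has no poles over $\bbC^\times$, and it lies in
$\calT_2\otimes\bbC$. It vanishes at both cusps and is therefore a multiple of
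$\chi$.

If $Q=0$, then $\dot\gamma=\rho\gamma'$ with $\rho$ even. The zeros of $b$ are the
two simple zeros $\beta_k$, so $\rho$ has the asserted poles. Suppose that its
$r+2$ residues vanish, so that $\rho$ is constant. After subtracting
$\rho\,(A',B')$, which satisfies all equations but the last two, we have
$\dot\gamma=0$. This says $2ae\dot B=b\dot A$. Hence
$(\dot A,\dot B)=(2ae\tilde e,b\tilde e)$ with $\tilde e\in\calT_r\otimes\bbC$,
which merely moves the double points. Since $\dot\xi_j=0$ and $x'(w_j)\ne0$, they
do not move, and $\tilde e$ is a multiple of $e$. So the original solution is a
combination of $(A',B')$ and $(2A,B)$, and the last two equations force it to
vanish.

The solution space thus has dimension at most $1+(r+2)$, and equality must hold.
This proves smoothness. It also shows that $Q\ne0$ occurs, and that the residues
are coordinates on the hyperplane $Q=0$.

Differentiating \eqref{eq:handle} at $m_0$ gives, with $\tau=\theta-w_j$,
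\[
 \gamma'=v+\tau v',\qquad
 \dot\gamma=(0,\dot\eta_j)+\Bigl(\frac{\dot I_j}{2\tau}-\dot{\hat w}_j\Bigr)v+\tau\dot v .
\]
As $v=\gamma'$ and $v'=\gamma''/2$ at $w_j$, we obtain \eqref{eq:etadot} and the
residue at $w_j$. Finally, if $\dot\gamma=\rho\gamma'$, then
$\dot\gamma'(\beta_k)\equiv\frac12(\res_{\beta_k}\rho\,d\theta)\,\gamma'''(\beta_k)$
modulo $n_k$. This gives the residue at $\beta_k$.
\end{proof}

\subsection{The closing conditions}
Let $\theta_1\ne\theta_2$ be real points at which $eb_1\ne0$. For $m\in\calN$ let
$\theta_k(m)$ be the nearby point where $x$ has the value $x_{m_0}(\theta_k)$, and
let $h_k(m)$ be the value of $y$ there. We write $\hat h_k=h_k-h_k(m_0)$ and
$\hat\eta_j=\eta_j-\eta_j(m_0)$.

\begin{lemma}\label{lem:expansion}
Suppose that $W(w_j)\ne0$ for all $j$ and that
\begin{equation}\label{eq:sign}
 \kappa_1\kappa_2\,\chi(\theta_1)\chi(\theta_2)<0 .
\end{equation}
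Then $(\hat h_1,s,I)$ are coordinates on $\calN$ centred at $m_0$. There are a
definite quadratic form $S$ on $\bbR^2$ and constants $C_j\ne0$ such that
\begin{align*}
 \hat h_2&=S(s)+O\bigl(|\hat h_1|+|s|^3+|s||I|+|I|^2\bigr),\\
 \hat\eta_j&=C_jI_j+O\bigl(|\hat h_1|+|s|^2+|I|^2\bigr).
\end{align*}
Moreover $\partial(\theta_2-\theta_1)/\partial s_1\ne0$ at $m_0$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:hdot}
 \dot\theta_k=-\frac{\dot x}{x'}(\theta_k),\qquad \dot h_k=\frac{Q}{x'}(\theta_k).
\end{equation}
Since $\chi(\theta_1)\ne0$, the kernel of $dh_1$ at $m_0$ is the hyperplane $Q=0$.
Proposition~\ref{prop:manifold} now gives the coordinates and, by
\eqref{eq:etadot}, the expansion of $\hat\eta_j$. It also shows that $dh_2$
vanishes on this hyperplane. For the vector $\partial/\partial s_1$ we have
$\rho=\frac12\cot\frac{\theta-\beta_1}2+\mathrm{const}$ and
$\dot\theta_k=-\rho(\theta_k)$, which proves the last claim.

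It remains to compute the Hessian of $h_2$ on the surface $\hat h_1=0$, $I=0$.
Take a curve in this surface through $m_0$. It is a deformation of genus $g$ with
constant periods. As in the previous proof, $Q_t=\det(\gamma_t',\dot\gamma_t)$
lies in $\calT_2$ for all $t$, and $Q_0=0$. By \eqref{eq:hdot} we have at $t=0$
\[
 \dot Q(\theta_1)=0,\qquad \ddot h_2=\dot Q(\theta_2)/x'(\theta_2).
\]
Now $\dot Q=\det(\dot\gamma',\dot\gamma)+\det(\gamma',\ddot\gamma)
=-\rho^2W+\det(\gamma',\ddot\gamma)$, and $\ddot\gamma$ is holomorphic near the
cusps. Hence
\[
 \dot Q(\beta_k)=-\tfrac12\kappa_k\dot s_k^2 .
\]
An element of $\calT_2$ is determined by its values at $\theta_1,\beta_1,\beta_2$.
Therefore
\[
 S(s)=-\frac{\kappa_1L_1s_1^2+\kappa_2L_2s_2^2}{4x'(\theta_2)},\qquad
 L_1=\frac{\sin\frac{\theta_2-\theta_1}2\,\sin\frac{\theta_2-\beta_2}2}
 {\sin\frac{\beta_1-\theta_1}2\,\sin\frac{\beta_1-\beta_2}2},
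\]
and $L_2$ is obtained by exchanging $\beta_1$ and $\beta_2$. The product $L_1L_2$
is a negative multiple of $\chi(\theta_2)/\chi(\theta_1)$. So $S$ is definite by
\eqref{eq:sign}.
\end{proof}

\subsection{Choice of the sym points}

\begin{proposition}\label{prop:choice}
Let $g\ge3$, $0<\phi<2\pi$ and $\epsilon_1\in\{0,1\}$. There are a bicuspidal pair
$(a,b)$ of genus $g$ and real points $\theta_1$ and $\theta_2=\theta_1+\phi$ that
satisfy \eqref{eq:sign} and the following conditions.
\begin{enumerate}
\item[(i)] The periods of $dx$ lie in $2\bbZ$, those of $dy$ are rational, and the
coefficients $\tau_1,\tau_2$ in {\rm(S1)} are positively oriented.
\item[(ii)] $x(\theta_1),x(\theta_2)\in\epsilon_1+2\bbZ$.
\item[(iii)] $a$ and $b_1$ have no common zero, and $x\notin\bbZ$ at every zero of
$b_1\det(b,b')$ that is not a zero of $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the pair of Proposition~\ref{prop:cusps}. By
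Proposition~\ref{prop:manifold} with $r=0$, the periods together with $s_1,s_2$
form a submersion. Real period vectors are those that vanish on the cycles reversed
by conjugation, and the rational ones are dense among them. So after a small
perturbation the pair is still bicuspidal, has the two further properties in
Proposition~\ref{prop:cusps}, and has rational periods. The set $s=0$ in its
manifold $\calN$ is an analytic curve of bicuspidal pairs. We denote its parameter
by $t$. Along it $Q$ is a nonzero multiple of $\chi$.

After passing to a subinterval, the zeros of $a$ and of $\det(b,b')$ are analytic
in $t$, and any two of them coincide either always or never. Let $w(t)$ be a zero
of $\det(b,b')$ that is not a zero of $a$. The velocity
$\dot\gamma+\gamma'\dot w$ of $\gamma(w(t))$ is nonzero. Indeed, its determinant
with $\gamma'$ is $Q(w)\ne0$ if $w$ is not a cusp, and its determinant with
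$\gamma''$ is $Q'(w)\ne0$ if $w$ is a cusp.

Fix $t_0$ and make a rational linear change of $(x,y)$. This does not affect the
sign of $\kappa_1\kappa_2$. By avoiding finitely many directions for $x$, we
achieve the following at $t_0$:
\begin{itemize}
\item each $x(w(t))$ has nonzero derivative;
\item the zeros of $b_1$ are simple and are not zeros of $a$;
\item $b_1$ has a zero $w_*$, not a cusp, such that $w_*+\phi$ is not a zero of
$ab_1$.
\end{itemize}
The last point is possible because $b_1/b_2$ is not constant and
$\det(b(\theta),b(\theta+\phi))$ has only finitely many zeros. At a zero of $b_1$
that is not a cusp we have $-y'\dot x=Q\ne0$. Hence $x(w(t))$ has nonzero
derivative for all points $w(t)$ named in (iii). After scaling $x$ and choosing
the sign of $y$, condition (i) holds.

Consider the map $\Psi(\theta,t)=(x_t(\theta),x_t(\theta+\phi))$ for real
$\theta$. Its Jacobian, and up to a nonzero factor the curvature of the curve
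$t=t_0$, are
\[
 x'(\theta)\dot x(\theta+\phi)-\dot x(\theta)x'(\theta+\phi),\qquad
 x'(\theta)x''(\theta+\phi)-x''(\theta)x'(\theta+\phi).
\]
The analytic continuations of both functions are nonzero at $w_*$, so neither
vanishes identically. Since the cusps are not antipodal,
$\chi(\theta)\chi(\theta+\phi)$ has a simple zero and takes both signs. Hence there
is a small rectangle in the $(\theta,t)$-plane on which \eqref{eq:sign} holds for
$\theta$ and $\theta+\phi$, on which $\Psi$ is a diffeomorphism, and on which the
lines $t=\mathrm{const}$ are mapped to strictly convex arcs.

Let $n$ be a large integer. The image of the rectangle under $n\Psi$ contains at
least a constant times $n^2$ points of $(\epsilon_1+2\bbZ)^2$. There are only
$O(n)$ values of $t$ for which one of the numbers $nx(w(t))$ is an integer. By
Jarn\'ik's theorem \cite{Jar}, a strictly convex arc of length $O(n)$ contains
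$O(n^{2/3})$ lattice points. So these values of $t$ account for $O(n^{5/3})$ of our
points. We take any of the remaining points and replace $x$ by $nx$.
\end{proof}

\section{Compact components of the moduli space}

Fix $g\ge3$, $H=\cot(\phi/2)$ with $0<\phi<2\pi$, and
$\epsilon=(\epsilon_1,\epsilon_2)\in\{0,1\}^2$. Take the data of
Proposition~\ref{prop:choice}. We shall use $(x,Ny)$, for a large integer $N$, as
the function \eqref{eq:gamma} of a torus. The point is that the manifold $\calN$
and all estimates on it do not depend on $N$.

Because $\tau_1,\tau_2$ are independent, there is $T>0$ such that
$|\lambda|^{1/2}|\Imag\gamma|$ has a positive lower bound on $\Imag\theta\ge T$.
We choose $T$ so that also $x\notin\bbZ$ on the boundary of
$R=\{|\Imag\theta|<T\}$. The points of $R$ with $x\in\bbZ$ are the zeros of $a$,
the points $\theta_1,\theta_2$, and finitely many others, which we take as
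$w_1,\dots,w_r$. By (iii), $b_1W$ vanishes neither at the $w_j$ nor at the
$\theta_k$. So Lemma~\ref{lem:expansion} applies. After shrinking $\calN$, every
$m=(A,B)\in\calN$ has the following properties.
\begin{itemize}
\item[(R1)] $\Imag\gamma\ne0$ for $\Imag\theta\ge T$.
\item[(R2)] The zeros of $\sin^2\pi x$ in $\overline R$, with multiplicity, are the
zeros of $A$ and double zeros at $\theta_1(m),\theta_2(m)$.
\end{itemize}
Property (R1) follows by continuity. For (R2), note that $x$ is an integer at the
zeros of $A$ and has even periods. So $\sin^2\pi x$ is holomorphic, depends
continuously on $m$, and has at least the stated zeros. At $m_0$ it has no others,
by (iii), and Hurwitz's theorem applies.

Let $\sigma=\pm1$ be the sign of $S$, and choose $C_0$ with $|S(s)|\ge3$ for
$|s|=C_0$. Let $\delta>0$ be small. Let $N$ be a positive integer such that
$N\,dy$ has even periods and $N\ge2\delta^{-3}$. Then we can choose real numbers
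$u_1,u_2$ with
\[
 |u_1|\le\delta^3,\qquad \delta^2\le\sigma u_2\le2\delta^2,\qquad
 N(h_k(m_0)+u_k)\in\epsilon_2+2\bbZ .
\]
Define the compact set
\[
 \calK=\bigl\{m\in\calN\ :\ \hat h_1=u_1,\ \hat h_2=u_2,\ |s|\le C_0\delta,\
 |I|\le\delta^{3/2},\ |\hat\eta_j|\le\delta^{7/4}\text{ for all }j\bigr\}.
\]

\begin{lemma}\label{lem:trap}
For sufficiently small $\delta$, independently of $N$, the following hold.
\begin{enumerate}
\item On $\calK$ we have $|s|<C_0\delta$ and $|I|<\delta^{3/2}$.
\item If $m\in\calK$ and $I_j(m)=0$, then $|\hat\eta_j(m)|<\delta^{7/4}$.
\item $\calK$ contains a point with $I=0$ and $\theta_2-\theta_1=\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $\hat h_1=u_1$, $|s|\le C_0\delta$ and $|I|\le\delta^{3/2}$,
Lemma~\ref{lem:expansion} gives
\[
 \hat h_2=S(s)+O(\delta^{5/2}),\qquad \hat\eta_j=C_jI_j+O(\delta^2).
\]
The first formula excludes $|s|=C_0\delta$ on $\calK$. The second gives
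$|I|=O(\delta^{7/4})$ on $\calK$, and it gives (2).

On the surface $\hat h_1=u_1$, $I=0$, the equation $\theta_2-\theta_1=\phi$ can be
solved for $s_1$. It defines a curve that starts at $|s|=O(\delta^3)$ and reaches
$|s|=C_0\delta$. Along this curve $\sigma\hat h_2$ passes from $O(\delta^{5/2})$ to
a value above $2\delta^2$. So $\hat h_2=u_2$ somewhere, which proves (3).
\end{proof}

We say that $f\in\calX$ \emph{belongs to} $m\in\calN$ if, for some choice of $z$
and of an oriented basis of the period lattice, its function \eqref{eq:gamma} is
$(x_m,Ny_m)$ and its sym points are $\theta_1(m),\theta_2(m)$. Let $K$ be the set
of $f\in\calX$ that belong to some $m\in\calK$. It is invariant under the group
defining $\calM$.

\begin{proposition}\label{prop:clopen}
The set $K$ is open and closed in $\calX$, and its image in $\calM$ is compact.
\end{proposition}

\begin{proof}
Let $f$ belong to $m=(A,B)\in\calK$. Then $\Delta_1^2-4=-4\sin^2\pi x$. By (R1)
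and the symmetry $\theta\mapsto\bar\theta$, all common zeros of $\Delta_1^2-4$ and
$\Delta_2^2-4$ lie in $R$.

\emph{$K$ is open.} Let $\tilde f$ be close to $f$, and use the same basis of
$\bbZ^2$. The monodromies of $\tilde f$ are close to those of $f$ on compact sets.
By Lemma~\ref{lem:apriori} the common zeros for $\tilde f$ also lie in $R$. In
particular all finite branch points of its spectral curve lie over $R$.

By (R2), $\tilde\Delta_1^2-4$ has exactly two zeros near each $\theta_k(m)$. They
form the double zero at the sym point of $\tilde f$. Its remaining $2G$ zeros in
$R$ define $\tilde A\in\calT_{2G}$ close to $A$. After a small rotation of
$\lambda$ and a scaling, $\tilde A$ has the top coefficient of $A$. By (S1),
$\tilde A$ is the branch polynomial of $\tilde f$ times a square. So the function
\eqref{eq:gamma} of $\tilde f$ is $(\tilde x,N\tilde y)$ with
$(\tilde x,\tilde y)'=\tilde B/\sqrt{\tilde A}$ and $\tilde B\in\calT_{G+1}^2$. On
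a small disc where $\Delta_1^2\ne4$ the joint eigenvalues depend continuously on
the immersion. Hence $\tilde B$ is close to $B$.

Put $\tilde m=(\tilde A,\tilde B)$. The periods of $(d\tilde x,Nd\tilde y)$, the
numbers $\xi_j(\tilde m)$, and the values of $(\tilde x,N\tilde y)$ at the sym
points are integers. They are close to the corresponding integers for $m$, and
therefore equal to them. So $\tilde m\in\calN$, the immersion $\tilde f$ belongs
to $\tilde m$, and $\hat h_k(\tilde m)=u_k$. The bounds on $s$ and $I$ persist by
Lemma~\ref{lem:trap}(1).

It remains to check the bound on $\hat\eta_j$. If $I_j(m)=0$, it persists by
Lemma~\ref{lem:trap}(2). If $I_j(m)\ne0$, then also $I_j(\tilde m)\ne0$, and for
both immersions the zeros of $q_j$ are branch points. By (S1) and
\eqref{eq:handle}, $N\eta_j(m)$ and $N\eta_j(\tilde m)$ are integers, so they are
equal. Thus $\tilde m\in\calK$.

\emph{$K$ is closed.} Let $f_n\to f$, where $f_n$ belongs to $m_n\in\calK$. After
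passing to a subsequence, $m_n\to m\in\calK$ and the choices of $z$ converge. The
lattice bases are determined by $m_n$ and so are bounded. We may therefore assume
that they all come from one basis of $\bbZ^2$. Then the monodromies and sym points
converge, and $f$ belongs to $m$.

\emph{The image is compact.} Let $f\in K$, and let $\zeta$ be as in (S3). The
monodromies commute with $\zeta|_{z=0}$, which vanishes nowhere. Hence
$M_i-\frac12\Delta_i=\psi_i\,\zeta|_{z=0}$ with $\psi_i$ holomorphic on
$\bbC^\times$, and
\[
 1-\tfrac14\Delta_i^2=\psi_i^2\det\zeta\qquad(i=1,2).
\]
So all zeros of $\lambda\det\zeta$ lie over $R$, and by (R2) there are at most
$2G+4$ of them. This polynomial has modulus $1/16$ at $0$, so it is uniformly
bounded on $|\lambda|=1$. On that circle $\zeta$ is a unimodular multiple of an
element of $\mathfrak{su}_2$, so its norm is a constant times $|\det\zeta|^{1/2}$.
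Thus the coefficients of $\zeta$, and with them $e^{\pm\omega}$, are uniformly
bounded. (This is the properness argument of \cite[Section~3]{HKS}.)

Elliptic regularity now bounds all derivatives of $\omega$. The oriented bases
$(\tau_1,\tau_2)$ and the pairs of distinct sym points range over compact sets.
Parametrize each torus by $z=\tau_1t_1+\tau_2t_2$ and normalize it by
$F_\lambda(0)=1$. These representatives form a relatively compact subset of
$\calX$, whose closure lies in $K$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $g\ge3$ and $H\in\bbR$, and fix a regular homotopy class of immersions
$\bbT\to\bbS^3$. Then $\calM$ has infinitely many compact connected components
with the following properties. Each contains a torus of this class with spectral
genus $g$ and mean curvature $H$, and none contains a torus of spectral genus less
than $g$.
\end{theorem}

\begin{proof}
At the point of Lemma~\ref{lem:trap}(3) all double points are closed. There
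$(x,Ny)$ has periods in $2\bbZ^2$ on a curve of genus $g$, and its values at
$\theta_1,\theta_2$ lie in $\epsilon+2\bbZ^2$. By (S2) it yields $f\in K$ with
spectral genus $g$, mean curvature $H$ and $\epsilon(f)=\epsilon$. By
Proposition~\ref{prop:clopen} the component of $f$ in $\calM$ is a closed subset of
the compact image of $K$.

For every torus in $K$, the $2g$ simple zeros of $A$ near the zeros of $a$ are
branch points, by (R2) and (S1). So its spectral genus is at least $g$.

Finally keep $\delta$ fixed and let $N\to\infty$. The area of the period
parallelogram in the coordinate $z$ is a function on $\calM$. On $K$ it lies
between two fixed positive multiples of $N$. Hence infinitely many of these
components are distinct.
\end{proof}

\begin{corollary}
Every regular homotopy class contains infinitely many minimal tori in $\bbS^3$
that cannot be deformed through \cmc\ tori into an equivariant torus. Every
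Hausdorff space that contains $\calM$ as an open subset has infinitely many
connected components.
\end{corollary}

\begin{proof}
Take $H=0$, and recall that equivariant tori have spectral genus at most one. The
image of $K$ is compact and open in $\calM$, so it is open and closed in the
larger space.
\end{proof}

In particular, adding sphere bouquets or other degenerate limits does not make the
moduli space of all \cmc\ tori connected. Two questions remain open. Theorems
\ref{thm:equivariant} and~\ref{thm:main} do not decide whether every torus of
spectral genus two can be deformed into a flat one. Nor does our argument apply to
arbitrary finite covers, since it depends on keeping $x$ fixed. We do not know
whether every \cmc\ torus has a finite cover that can be deformed into a flat
torus.

\begin{thebibliography}{99}

\bibitem{AndL} B.~Andrews and H.~Li, \emph{Embedded constant mean curvature tori
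in the three-sphere}, J. Differential Geom. \textbf{99} (2015), 169--189.

\bibitem{Bob} A.~I.~Bobenko, \emph{All constant mean curvature tori in $\bbR^3$,
$S^3$, $H^3$ in terms of theta-functions}, Math. Ann. \textbf{290} (1991),
209--245.

\bibitem{Bre} S.~Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson
conjecture}, Acta Math. \textbf{211} (2013), 177--190.

\bibitem{CKKS} E.~Carberry, M.~Kilian, S.~Klein and M.~U.~Schmidt, \emph{The space
of genus two spectral curves of constant mean curvature tori in $\bbR^3$},
arXiv:2110.00436.

\bibitem{CarO} E.~Carberry and R.~Ogilvie, \emph{Whitham deformations and the
space of harmonic tori in $\bbS^3$}, arXiv:1802.04950.

\bibitem{CarS} E.~Carberry and M.~U.~Schmidt, \emph{The closure of spectral data
for constant mean curvature tori in $\bbS^3$}, J. Reine Angew. Math. \textbf{721}
(2016), 149--166.

\bibitem{EKT} N.~M.~Ercolani, H.~Kn\"orrer and E.~Trubowitz, \emph{Hyperelliptic
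curves that generate constant mean curvature tori in $\bbR^3$}, Integrable systems
(Luminy, 1991), Progr. Math. \textbf{115}, Birkh\"auser, 1993.

\bibitem{GriS} P.~G.~Grinevich and M.~U.~Schmidt, \emph{Period preserving
nonisospectral flows and the moduli space of periodic solutions of soliton
equations}, Phys. D \textbf{87} (1995), 73--98.

\bibitem{HOS} N.~Hasse, R.~Ogilvie and M.~U.~Schmidt, \emph{A new invariant for
doubly periodic solutions of the sinh-Gordon equation}, arXiv:2610.39935.

\bibitem{HKS} L.~Hauswirth, M.~Kilian and M.~U.~Schmidt, \emph{Mean-convex
Alexandrov embedded constant mean curvature tori in the 3-sphere}, Proc. London
Math. Soc. \textbf{112} (2016), 588--622; arXiv:1309.4278.

\bibitem{Hit} N.~J.~Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere},
J. Differential Geom. \textbf{31} (1990), 627--710.

\bibitem{Jag} C.~Jaggy, \emph{On the classification of constant mean curvature
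tori in $\bbR^3$}, Comment. Math. Helv. \textbf{69} (1994), 640--658.

\bibitem{Jar} V.~Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven},
Math. Z. \textbf{24} (1926), 500--518.

\bibitem{KSS} M.~Kilian, M.~U.~Schmidt and N.~Schmitt, \emph{Flows of constant
mean curvature tori in the 3-sphere: the equivariant case}, J. Reine Angew. Math.
\textbf{707} (2015), 45--86; arXiv:1011.2875.

\bibitem{Ogi} R.~Ogilvie, \emph{Whitham deformations of nodal spectral curves of
the sinh-Gordon equation}, arXiv:2610.40197.

\bibitem{Pin} U.~Pinkall, \emph{Regular homotopy classes of immersed surfaces},
Topology \textbf{24} (1985), 421--434.

\bibitem{PinS} U.~Pinkall and I.~Sterling, \emph{On the classification of constant
mean curvature tori}, Ann. of Math. \textbf{130} (1989), 407--451.

\end{thebibliography}

\end{document}
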